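\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\tO{\widetilde O}
\newcommand\E{\mathbb E}
\newcommand\eps{\varepsilon}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\bary}{bar}

\begin{document}
\title{Coloring 3-colorable graphs with $O(n^{0.1163})$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how few colors a polynomial-time algorithm needs for a 3-colorable graph with $n$ vertices. We add one family of constraints to the vector coloring program, bounding the angle between the neighborhoods of adjacent vertices. We then round the resulting semi-definite program (SDP) with no assumption on the degrees.

This gives a randomized algorithm that uses $O(n^{0.1163})$ colors. It improves on the $\tO(n^{0.19747})$ colors of Kawarabayashi, Thorup, and Yoneda \cite{KTY24}, and on the best later bound, $O(n^{0.1537})$, of Deguchi, Kawarabayashi, Yoneda, and Yoneda \cite{DKYY26}.
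\end{abstract}

\section{Introduction}
Deciding whether a graph is 3-colorable is NP-hard. It is therefore natural to ask how many colors an efficient algorithm needs when it is promised that three suffice.

The first answers were combinatorial. Wigderson \cite{Wig83} used $O(n^{1/2})$ colors and Blum \cite{Blum94} used $\tO(n^{3/8})$. Karger, Motwani, and Sudan \cite{KMS98} introduced vector colorings and reached $\tO(n^{1/4})$. Blum and Karger \cite{BK97} joined the two approaches and reached $\tO(n^{3/14})$. Better SDP rounding lowered the exponent to $0.2111$ \cite{ACC06} and $0.2072$ \cite{Chl07}. Better combinatorial algorithms lowered it to $0.19996$ \cite{KT17} and, in 2024, to $0.19747$ \cite{KTY24}.

In 2026 the SDP side moved again. Bansal, Huang, and Lee \cite{BHL26} obtained the exponent $0.19539$, Makarychev and Makarychev \cite{MM26} obtained $0.17794$, Narang and Tang \cite{NT26} obtained $0.1751$, and Anand \cite{Ana26} obtained $4/23$. The best previous exponent we know of is $0.1537$, due to Deguchi, Kawarabayashi, Yoneda, and Yoneda \cite{DKYY26}.

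As for lower bounds, a recent preprint of Fei, Minzer, and Wang \cite{FMW26} shows that achieving any constant number of colors is NP-hard. Feige, Langberg, and Schechtman \cite{FLS04} constructed vector 3-colorable graphs with chromatic number above $n^{0.157}$. A smaller exponent therefore requires more than a plain vector coloring.

\subsection{Rounding without a degree bound, and our main result}
\paragraph{Balancing two algorithms}
The recent bounds all split the problem at a degree $\Delta$. For minimum degree $\Delta>\sqrt n$, the algorithm of \cite{KTY24} makes progress towards $(n/\Delta)^{1/2}n^{o(1)}$ colors. For maximum degree $\Delta$ one rounds an SDP, and the guarantee weakens as $\Delta$ grows.

\paragraph{Our result}
We use a single rounding procedure for all degrees.
\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, with high probability, colors any 3-colorable graph on $n$ vertices with $O(n^{0.1163})$ colors.
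\end{theorem}
Whether $n^{c}$ colors can be achieved for every $c>0$ remains open. We have not optimized all constants, but our final inequality cannot give an exponent below $1/9$; see the end of Section~\ref{sec:trim}.

\paragraph{Techniques}
In a vector coloring, the directions from a vertex $u$ towards its neighbors span a subspace $B_u$. For a true 3-coloring drawn in the plane, $B_u$ is a line, and the lines of adjacent vertices meet at $60^\circ$. The SDP can enforce that this angle is at least $60^\circ$. The projections of a Gaussian vector $g$ onto $B_u$ and $B_v$ are then only weakly dependent, and we use this twice.

First, score each oriented edge by how much the inner product with $g$ increases along it. The best edge in the graph is the favorite of both its ends. Weak dependence bounds the probability that an edge is such a mutual favorite, and a reweighting procedure turns this bound into information about the neighborhood of most vertices. Second, we use that information to trim the event on which a vertex is selected. Weak dependence now bounds the probability that both ends of an edge are selected.

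Both steps use an inequality for log-concave functions that improves on Gaussian hypercontractivity at the price of a term involving barycenters. In the first step the two ends of an edge see $g$ and $-g$, while in the second both see $g$. Because of this change of sign, the two barycenter terms compensate each other.

Our final step refines the threshold rounding of \cite{KMS98}. Gaussian local maxima were used for coloring in \cite{DKYY26}. The idea of applying Ehrhard's inequality to one small and one very large convex set comes from \cite{MM26,DKYY26}; see also \cite{Ana26}. Our two loops are in the spirit of the multiplicative weights method \cite{AHK12}.

\section{Preliminaries}
Let $G=(V,E)$ be 3-colorable with $n=|V|$ large. We may assume that there are no isolated vertices. An \emph{arc} is an edge with an orientation. Logarithms are natural unless a base is given, and $\tO$ hides powers of $\log n$. We write $A\lesssim B$ if $A\le n^{o(1)}B$, uniformly over vertices and edges.

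\paragraph{Progress}
We need only one of Blum's types of progress \cite{Blum94}. If we can find an independent set of size $\Omega(n^{1-c})$ in every 3-colorable graph, then removing such sets repeatedly gives an $O(n^c)$-coloring.

\paragraph{The relaxation}
We ask for unit vectors $x_u$ with $\ip{x_u}{x_v}=-1/2$ on every edge. For an arc $uv$ put
\[s_{uv}=(x_u+2x_v)/\sqrt3 .\]
Let $B_u$ be the span of the $s_{uv}$ over the neighbors $v$ of $u$, and let $\Pi_u$ be the orthogonal projection onto $B_u$. For every edge $uv$ we also require
\[4\ip p{p'}\le |p|^2+|p'|^2\qquad\text{for all }p=\sum_{w\in N(u)}\alpha_ws_{uw},\quad p'=\sum_{w\in N(v)}\beta_ws_{vw}.\]
This says that a quadratic form in $(\alpha,\beta)$ is positive semi-definite. Its entries are linear in the Gram matrix of the $x_u$, so we have an SDP of polynomial size. It is feasible: map the three color classes to the corners of an equilateral triangle. Rescaling $p$ and $p'$ shows that
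\begin{equation}\label{eq:angle}
\|\Pi_u\Pi_v\|\le 1/2\qquad\text{for every edge }uv.
\end{equation}
For $s=s_{uv}$ and $s'=s_{vu}$, direct calculation gives
\begin{equation}\label{eq:geom}
\begin{gathered}
|s|=|s-s'|=|x_u+x_v|=1,\qquad 2(s-s')=s-\sqrt3\,x_u=\sqrt3\,x_v-s',\\
\Pi_ux_u=0,\qquad \Pi_ux_v=\tfrac{\sqrt3}2s,\qquad \Pi_us'=\tfrac12s .
\end{gathered}
\end{equation}

\paragraph{Gaussian tools}
Throughout, $g$ is a standard Gaussian vector, $\gamma$ is its law, and $\E$ without a subscript is expectation over $g$. The standard normal distribution function is $\Phi$. The \emph{barycenter} of a function $h\ge0$ is $\bary(h)=\E[g\,h]/\E h$.

For a probability measure $P$ on a Euclidean space, $D(P)$ is its relative entropy with respect to the standard Gaussian on that space. For $f\ge 0$, Jensen's inequality gives
\begin{equation}\label{eq:gibbs}
\E_P\log f\le D(P)+\log\E f .
\end{equation}
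Let $P$ be proportional to $h\gamma$. Taking $f=e^{\ip g{\bary(h)}}$, and using Jensen's inequality again for the upper bound, we get
\begin{equation}\label{eq:barysize}
\tfrac12|\bary(h)|^2\le D(P)\le\log\big(\E h^2/(\E h)^2\big).
\end{equation}

Pr\'ekopa's theorem \cite{Pre73} says that marginals of log-concave functions are log-concave. Thus, for log-concave $h$, the function $z\mapsto\log\E h(g+z)$ is concave. Its gradient at $0$ is $\bary(h)$, so
\begin{equation}\label{eq:subg}
\E\big[h\,e^{\ip gz}\big]=e^{|z|^2/2}\,\E h(g+z)\le \E h\cdot e^{\ip{\bary(h)}z+|z|^2/2}.
\end{equation}
\begin{theorem}[Ehrhard \cite{Ehr83}]\label{thm:ehr}
For convex sets $A_1,A_2$ of positive measure and $0<r<1$,
\[\Phi^{-1}\big(\gamma(rA_1+(1-r)A_2)\big)\ge r\,\Phi^{-1}(\gamma(A_1))+(1-r)\,\Phi^{-1}(\gamma(A_2)).\]
\end{theorem}

\paragraph{Precision}
We describe the algorithm with exact expectations and an exact SDP solution. Every random variable that the algorithm averages has second moment $n^{O(1)}$, and every expectation that it divides by is at least $n^{-O(1)}$. Polynomially many samples therefore give all values to any inverse polynomial accuracy, with high probability. This affects only constant factors below.

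If the SDP is solved with error $2^{-n}$, give each $s_{uv}$ a private extra coordinate of size $2^{-n/4}$. This restores \eqref{eq:angle} exactly. The identities \eqref{eq:geom} then hold up to $2^{-\Omega(n)}$, which our error terms absorb.

\section{The rounding algorithm}\label{sec:alg}
We look for an independent set of size $n^{1-o(1)}/k$, where
\[k=n^{0.116295},\qquad \rho=\sqrt{2\log k},\qquad \lambda=7\rho .\]
Algorithm~\ref{alg:main} has two loops, and its terms are defined below. The first loop runs for $R=\ell(\ell+1)$ rounds, where $\ell=\lceil\log_2(n^2e^{2\lambda^2+1})\rceil=O(\log n)$.

\begin{algorithm}[ht]
\caption{Finding a large independent set}\label{alg:main}
solve the SDP and set $\omega_e\leftarrow1$ for every edge $e$\;
\For(\quad// weighting loop){$R$ rounds}{simultaneously double $\omega_e$ for all underweight edges $e$\;}
extract $U$, $\eps$ and the values $M_{uv},y_{uv}$ by Lemma~\ref{lem:data}\;
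set $W_u\leftarrow0$ for every $u\in U$\;
\While(\quad// trimming loop){some arc $uv$ of $G[U]$ fails its test $T$}{$W_u\leftarrow W_u+\eta T$\;}
sample $g$ and select each $u\in U$ independently with probability $\varphi_u(g)$\;
delete one end of every edge between selected vertices and return the rest\;
\end{algorithm}

\subsection{Weighting loop}
Given edge weights $\omega_{uv}=\omega_{vu}\ge1$, define
\begin{align*}
Z_u(g)&=\sum_{v\in N(u)}\omega_{uv}e^{\lambda\ip g{s_{uv}}},& \zeta_u&=\E Z_u^{-1/3},& F_{uv}(g)&=Z_u(g)^{-4/3}e^{\lambda\ip g{s_{uv}}},\\
\pi_{uv}&=\omega_{uv}\,\E F_{uv}/\zeta_u,& M_{uv}&=\E F_{uv}/\zeta_u^4,& y_{uv}&=\bary(F_{uv}).
\end{align*}
Note that $\sum_v\pi_{uv}=1$. The function $F_{uv}$ is log-concave and depends only on $\Pi_ug$, so $y_{uv}\in B_u$. Put $a_{uv}=y_{uv}-\frac\lambda5s_{uv}$. For an edge $e=uv$, let
\begin{equation}\label{eq:tau}
\begin{aligned}
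C_e&=\tfrac1{20}\lambda^2+\tfrac9{32}|a_{uv}-a_{vu}|^2-\tfrac38\big(|a_{uv}|^2+|a_{vu}|^2\big),\\
\tau_e&=(M_{uv}M_{vu})^{1/4}\exp(-C_e).
\end{aligned}
\end{equation}
The number $\tau_e$ will control the probability that both ends of $e$ are selected. We call $e$ \emph{underweight} if
\[\tau_e>nR^2(\pi_{uv}+\pi_{vu}).\]
The next lemma, proved in Section~\ref{sec:weight}, records all that we need from this loop.

\begin{lemma}\label{lem:data}
From the weighting loop we can compute a set $U$ of $\Omega(n/\log n)$ vertices, a number $0\le\eps=O(\rho)$, and values $M_{uv}>0$ and $y_{uv}\in B_u$ for the arcs of $G[U]$, with the following properties.
\begin{enumerate}
\item[(i)] Each $u\in U$ has a set $K_u$ with $\gamma(K_u)\ge e^{-\eps^2/2}$ such that, for all arcs $uv$ of $G[U]$ and all $z$,
\[\E\big[e^{\ip g{\lambda s_{uv}+z}}\,\big|\,g\in K_u\big]\le M_{uv}\exp\big(-\tfrac32\eps^2+\ip{y_{uv}}z+\tfrac12|z|^2\big).\]
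\item[(ii)] The numbers $\tau_e$ that \eqref{eq:tau} assigns to the edges of $G[U]$ sum to $\tO(n^2)$.
\item[(iii)] $|\log M_{uv}|=O(\log n)$ and $|y_{uv}|=O(\rho)$.
\end{enumerate}
\end{lemma}

\subsection{Trimming loop}
The parameters of the second loop depend on $\eps$. They come from the following lemma, proved in Section~\ref{sec:trim}.

\begin{lemma}\label{lem:param}
Given $\eps\ge0$, we can find $t,\delta,\xi\ge0$ and $\mu\in[\rho,3\rho]$ such that $t^2+\delta^2=\rho^2$, $\ \lambda\eps-2\mu\xi=(\lambda+2\mu)\delta$, and
\[\Psi:=\sqrt3(\lambda+2\mu)t-\tfrac1{10}\lambda^2+\tfrac32\eps^2-\xi^2-\mu^2-\tfrac32t^2+\tfrac12\delta^2\ \ge\ 8.599\,\rho^2 .\]
\end{lemma}
Since $\eps=O(\rho)$, all four parameters are $O(\rho)$. Put
\[\nu=\frac{\lambda+2\mu}3,\qquad r=\frac\lambda{\lambda+2\mu},\qquad \kappa=3r^2+\tfrac32(1-r)^2,\qquad p_0=e^{-2}\,\Phi(-\delta-2).\]
From Lemma~\ref{lem:param} and $7/13\le r<1$ we get
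\begin{equation}\label{eq:r}
r\eps-(1-r)\xi=\delta,\qquad 1\le\kappa\le3,\qquad 8r^2\ge1+\kappa .
\end{equation}
For an arc $uv$ of $G[U]$, let
\[b_{uv}=\tfrac13\log M_{uv}-\tfrac12\eps^2+\tfrac13(\xi^2+\mu^2),\qquad c_{uv}=r\,y_{uv}+(1-r)\mu\,s_{uv}.\]
A \emph{test function of $u$} is a function
\[T_{uv,z}(g)=\exp\big(\ip g{\nu s_{uv}+z}-b_{uv}-\ip{c_{uv}}z-\tfrac\kappa2|z|^2\big),\qquad z\in B_u .\]
Each vertex $u\in U$ maintains a nonnegative combination $W_u$ of its test functions. It determines the selection probability $\varphi_u$ through
\[f_u(g)=p_0\,e^{-W_u(g)}/\E e^{-W_u},\qquad \varphi_u(g)=f_u(g)\cdot\mathbf 1\big[t\le\ip g{x_u}\le t+1\big].\]
Both functions are log-concave, and $f_u$ depends only on $\Pi_ug$. We will see that $f_u\le1$.

Call an edge $uv$ \emph{active} if $\E\varphi_u\varphi_v\ge n^{-2}$. Only arcs of active edges are tested. The test of such an arc $uv$ is $T=T_{uv,z}$ with
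\begin{equation}\label{eq:z}
z=\big(\Pi_u\bary(\varphi_u\varphi_v)-c_{uv}\big)/\kappa ,
\end{equation}
and the arc \emph{fails} if $\E f_uT>p_0\log^2n$. The step size is $\eta=n^{-c}$ for a sufficiently large integer constant $c$.

\section{Introducing centered entropy}
For a probability measure $P$ with mean $S$, define
\[D_0(P)=D(P)-|S|^2/2 .\]
This is nonnegative by \eqref{eq:barysize}. In this section $uv$ is a fixed edge, and $P_u,P_v$ are the marginals of $P$ on $B_u,B_v$.

\begin{lemma}\label{lem:entropy}
If $P$ has a bounded log-concave density with respect to $\gamma$, then
\[D_0(P_u)+D_0(P_v)\le\tfrac54D_0(P).\]
\end{lemma}
With $3/2$ in place of $5/4$, this holds for all $P$ and is the entropy form \cite{CC09} of Nelson's hypercontractive inequality \cite{Nel73}. That centering can improve hypercontractivity is also a theme of Nakamura and Tsuji \cite{NTs22}.

\begin{proof}
Let $Y\sim P$ be independent of $g$, and put $Y_\theta=e^{-\theta}Y+\sqrt{1-e^{-2\theta}}\,g$. For $\theta>0$, the density $h_\theta$ of $Y_\theta$ with respect to $\gamma$ is smooth and positive, and it is log-concave by Pr\'ekopa's theorem. Let
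\[H_\theta=-\nabla^2\log h_\theta,\qquad I(\theta)=\E_{Y_\theta}|\nabla\log h_\theta|^2,\qquad J(\theta)=\E_{Y_\theta}\|H_\theta\|_F^2 .\]
The classical identities of de Bruijn and Bakry--\'Emery \cite[Chapter 5]{BGL14} state that $D(P)=\int_0^\infty I$ and $I'=-2I-2J$. Moreover,
\[e^\theta\,\nabla\log h_\theta(Y_\theta)=\frac{\E[Y\mid Y_\theta]-e^{-\theta}Y_\theta}{1-e^{-2\theta}}\]
tends in $L^2$ to the mean $S$ of $P$ as $\theta\to\infty$. Hence $e^{2\theta}I(\theta)=|S|^2+2\int_\theta^\infty e^{2\sigma}J(\sigma)\,d\sigma$. Integrating once more gives
\begin{equation}\label{eq:D0}
D_0(P)=\int_0^\infty(e^{2\theta}-1)\,J(\theta)\,d\theta .
\end{equation}

The same formula holds for $P_u$, with $\Pi_uY_\theta$ in place of $Y_\theta$. Let $H^u_\theta$ and $J_u$ be the corresponding quantities. Differentiating the marginal density twice gives
\[H^u_\theta=\E\big[\Pi_uH_\theta\Pi_u\,\big|\,\Pi_uY_\theta\big]-\operatorname{Cov}\big(\Pi_u\nabla\log h_\theta\,\big|\,\Pi_uY_\theta\big).\]
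By Pr\'ekopa's theorem, $H^u_\theta\succeq0$. The Frobenius norm is monotone on positive semi-definite matrices, so we may drop the covariance. Jensen's inequality then gives $J_u\le\E_{Y_\theta}\|\Pi_uH_\theta\Pi_u\|_F^2$, and likewise for $v$.

The maps $H\mapsto\Pi_uH\Pi_u$ and $H\mapsto\Pi_vH\Pi_v$ are orthogonal projections on the space of matrices. By \eqref{eq:angle} their product has norm at most $1/4$, so their sum has norm at most $5/4$. Thus $J_u+J_v\le\frac54J$, and \eqref{eq:D0} completes the proof.
\end{proof}

We apply the lemma in the following form.
\begin{lemma}\label{lem:two}
Let $h$ be bounded and log-concave, with $\E h>0$ and $S=\bary(h)$. Suppose that $h\le(ff')^{3/4}$, where $f\ge0$ depends only on $\Pi_ug$ and $f'\ge0$ only on $\Pi_vg$. Then, for all $z\in B_u$ and $z'\in B_v$,
\[\log\E h\le-\tfrac12|S|^2+\tfrac38\big(|\Pi_uS|^2+|\Pi_vS|^2\big)+\tfrac34\log\E\big[fe^{\ip{g-S}z}\big]+\tfrac34\log\E\big[f'e^{\ip{g-S}{z'}}\big].\]
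\end{lemma}
\begin{proof}
Let $P$ be proportional to $h\gamma$. Then
\[\log\E h=\E_P\log h-D(P)\le\tfrac34(\E_P\log f+\E_P\log f')-D(P).\]
By Lemma~\ref{lem:entropy} and $3/4\le4/5$, we have $D(P)\ge\frac12|S|^2+\frac34(D_0(P_u)+D_0(P_v))$. Since $P$ has mean $S$, inequality \eqref{eq:gibbs} on $B_u$ gives
\[\E_P\log f\le D_0(P_u)+\tfrac12|\Pi_uS|^2+\log\E\big[fe^{\ip{g-S}z}\big].\]
The same holds for $f'$. Substituting these three bounds proves the lemma.
\end{proof}

\section{Analyzing the weighting loop}\label{sec:weight}
We now prove Lemma~\ref{lem:data}. For given $g$, assign to each arc $uv$ the mass $\omega_{uv}e^{2\lambda\ip g{s_{uv}-s_{vu}}}$. Let $Z(g)$ be the total mass and $P_g$ the resulting distribution on arcs. Put
\[X_{uv}(g)=\omega_{uv}e^{\lambda\ip g{s_{uv}}}/Z_u(g).\]
By \eqref{eq:geom}, the probability of the arc $uv$ given that the tail is $u$ equals $X_{uv}(g)$. Its probability given that the head is $v$ equals $X_{vu}(-g)$.

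\paragraph{Mutual favorites.}
We first bound the product of these two probabilities.
\begin{lemma}\label{lem:mutual}
For every edge $e=uv$, we have $\E[X_{uv}(g)X_{vu}(-g)]\le\pi_{uv}\pi_{vu}/\tau_e$.
\end{lemma}
\begin{proof}
Write $s,y,a,F$ for the objects belonging to the arc $uv$, and $s',y',a',F'$ for those belonging to $vu$. The function $h(g)=X_{uv}(g)X_{vu}(-g)$ is log-concave and at most $1$. Let $S$ be its barycenter. We apply Lemma~\ref{lem:two} with $f(g)=X_{uv}(g)^{4/3}$ and $f'(g)=X_{vu}(-g)^{4/3}$.

Here $f=\omega_e^{4/3}Fe^{\lambda\ip gs/3}$. For $z=\Pi_uS-y-\frac\lambda3s$, inequality \eqref{eq:subg} gives
\[\log\E\big[fe^{\ip{g-S}z}\big]\le\tfrac43\log\omega_e+\log\E F+\tfrac\lambda3\ip Ss-\tfrac12|\Pi_uS-y|^2 .\]
The analogous bound for $f'$ has $-S$ in place of $S$. With $d=\frac\lambda4(s-s')+\frac34(y-y')$, we obtain
\[\log\frac{\E h}{\omega_e^2(\E F\,\E F')^{3/4}}\le-\tfrac12|S|^2+\ip Sd-\tfrac38(|y|^2+|y'|^2)\le\tfrac12|d|^2-\tfrac38(|y|^2+|y'|^2).\]
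Substitute $y=\frac\lambda5s+a$ and $y'=\frac\lambda5s'+a'$, so that $d=\frac{2\lambda}5(s-s')+\frac34(a-a')$. By \eqref{eq:geom},
\[\ip{s-s'}{a-a'}=\tfrac12\big(\ip sa+\ip{s'}{a'}\big).\]
Hence the terms linear in $a,a'$ cancel, and the upper bound equals $C_e$. Finally, the definitions give $\omega_e^2(\E F\,\E F')^{3/4}\exp(C_e)=\pi_{uv}\pi_{vu}/\tau_e$.
\end{proof}

\paragraph{The weights stay small.}
Underweight edges carry little of $P_g$, so doubling them hardly changes $Z$.
\begin{lemma}\label{lem:double}
Each edge is doubled at most $\ell$ times.
\end{lemma}
\begin{proof}
Fix a round, and let $A$ be the set of arcs of underweight edges. Let $P_g^1$ and $P_g^2$ be the distributions of the tail and the head. By Cauchy--Schwarz,
\[P_g(A)^2\le\sum_{uv\in A}\frac{P_g(uv)^2}{P^1_g(u)P_g^2(v)}\cdot\sum_{uv\in A}P^1_g(u)P^2_g(v)\le\sum_{uv\in A}X_{uv}(g)X_{vu}(-g).\]
For an underweight edge $e=uv$ we have $\pi_{uv}\pi_{vu}/\tau_e\le(\pi_{uv}+\pi_{vu})/(4nR^2)$. The $\pi_{uv}$ sum to $n$ over all arcs. Lemma~\ref{lem:mutual} therefore gives $\E[P_g(A)^2]\le1/(2R^2)$, and so $\E P_g(A)\le1/R$.

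The round multiplies $Z(g)$ by $1+P_g(A)$. Thus $\E\log Z$ grows by at most $1$ over all $R$ rounds. Initially $\E\log Z\le\log\E Z\le2\log n+2\lambda^2$. At all times $\E\log Z\ge\log\omega_e$ for every $e$, as we see by keeping a single term of $Z$. Hence $\omega_e\le2^\ell$.
\end{proof}

In particular, $\E Z_u\le n^{O(1)}$ throughout, so Jensen's inequality gives $\zeta_u,\E F_{uv}\ge n^{-O(1)}$. Both $Z_u^{-1/3}$ and $F_{uv}$ are at most $e^{-\lambda\ip g{s_{uv}}/3}$, so their second moments are $n^{O(1)}$. Together with \eqref{eq:barysize}, this shows that property (iii) holds in every round.

\begin{proof}[Proof of Lemma~\ref{lem:data}]
Divide the rounds into $\ell$ blocks of $\ell+1$ consecutive rounds. Each $\zeta_u$ is non-increasing, and by Lemma~\ref{lem:double} it drops by a total factor of at most $2^{\ell/3}$. So it drops by more than a factor $2$ in at most $\ell/3$ blocks. Hence there is a block and a set $U_0$ of at least $2n/3$ vertices whose $\zeta_u$ drop by at most a factor $2$ in that block.

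For each edge, the block contains a round in which the edge is not underweight. Record $M$ and $y$ for both of its arcs from such a round. The edges recorded in any one round have $\sum\tau_e\le n^2R^2$. Therefore all recorded $\tau_e$ sum to $\tO(n^2)$.

Let $Z_u$ and $\zeta_u$ now denote the values at the end of the block. Since $Z_u$ only grows, \eqref{eq:subg} applied in the recorded round gives, for $u\in U_0$,
\begin{equation}\label{eq:recorded}
\E\big[Z_u^{-4/3}e^{\ip g{\lambda s_{uv}+z}}\big]\le16\,\zeta_u^4M_{uv}\,e^{\ip{y_{uv}}z+|z|^2/2}.
\end{equation}
By the moment bounds above, half of the mean of $Z_u^{-1/3}$ comes from values between $\zeta_u/4$ and $n^{O(1)}$. This range meets $O(\log n)$ dyadic intervals. We can therefore find $\beta_u\le n^{O(1)}$ such that $K_u=\{Z_u^{-1/3}\ge\beta_u\}$ satisfies
\[\beta_u\gamma(K_u)=\Omega(\zeta_u/\log n).\]
In particular $\gamma(K_u)\ge n^{-O(1)}$. Restricting \eqref{eq:recorded} to $K_u$ yields
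\[\E\big[e^{\ip g{\lambda s_{uv}+z}}\,\big|\,g\in K_u\big]\le O(\log^4n)\,\gamma(K_u)^3M_{uv}\,e^{\ip{y_{uv}}z+|z|^2/2}.\]
Choose $\eps$ so that $e^{-\eps^2/2}\le\gamma(K_u)\le2e^{-\eps^2/2}$ for $\Omega(n/\log n)$ vertices of $U_0$, and let $U$ be the set of these vertices. Multiplying all $M_{uv}$ by a common factor $O(\log^4n)$ gives (i) and preserves (ii) and (iii).
\end{proof}

\section{Analysis of the trimming loop}\label{sec:trim}
\paragraph{Trimming leaves enough mass.}
This is where we use Ehrhard's inequality.
\begin{lemma}\label{lem:mass}
Let $W$ be a nonnegative combination of test functions of $u$ whose coefficients sum to at most $1$. Then $\E e^{-W}\ge p_0$.
\end{lemma}
\begin{proof}
For $T=T_{uv,z}$, put $z_1=3rz$ and $z_2=\mu s_{uv}+\frac32(1-r)z$, and define
\begin{align*}
T_1(g)&=M_{uv}^{-1}\exp\big(\ip g{\lambda s_{uv}+z_1}+\tfrac32\eps^2-\ip{y_{uv}}{z_1}-\tfrac12|z_1|^2\big),\\
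T_2(g)&=\exp\big(\ip g{z_2}-\tfrac12|z_2|^2-\tfrac12\xi^2\big).
\end{align*}
Since $r\nu=\lambda/3$ and $(1-r)\nu=2\mu/3$, we have
\[T\big(rg_1+(1-r)g_2\big)=T_1(g_1)^{1/3}\,T_2(g_2)^{2/3}.\]
Also $\E[T_1\mid g\in K_u]\le1$ by Lemma~\ref{lem:data}(i), and $\E T_2=e^{-\xi^2/2}$.

Form $W_1$ and $W_2$ from the functions $T_1$ and $T_2$, using the coefficients of $W$. The sets $A_i=\{W_i\le2\}$ are convex. By Markov's inequality and standard Gaussian tail bounds,
\[\gamma(A_1)\ge\tfrac12e^{-\eps^2/2}\ge\Phi(-\eps),\qquad\gamma(A_2)\ge1-\tfrac12e^{-\xi^2/2}\ge\Phi(\xi-2).\]
H\"older's inequality shows that $W\le2$ on $rA_1+(1-r)A_2$. By Theorem~\ref{thm:ehr} and \eqref{eq:r}, this set has measure at least $\Phi(-\delta-2)$.
\end{proof}

\begin{lemma}\label{lem:stop}
Each $W_u$ is updated fewer than $1/\eta$ times, and $f_u\le1$ throughout.
\end{lemma}
\begin{proof}
As long as no vertex has had more than $1/\eta$ updates, Lemma~\ref{lem:mass} gives $\E e^{-W_u}\ge p_0$ and hence $f_u\le1$ for all $u$. By \eqref{eq:barysize}, an active edge then has $|\bary(\varphi_u\varphi_v)|=O(\rho)$. So the vector $z$ in \eqref{eq:z} has length $O(\rho)$, and every test satisfies $\E T^2\le n^{O(1)}$. We choose $\eta$ so that $\eta\,\E T^2\le p_0$.

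Using $e^{-a}\le1-a+a^2$ for $a\ge0$, a failed test gives
\[\E e^{-W_u-\eta T}\le(1-\eta\log^2n+\eta)\,\E e^{-W_u}.\]
After $1/\eta$ updates we would have $\E e^{-W_u}\le e^{1-\log^2n}<p_0$, contradicting Lemma~\ref{lem:mass}.
\end{proof}

\paragraph{Few edges are selected.}
In the next lemma, the barycenter terms from our two uses of Lemma~\ref{lem:two} meet.
\begin{lemma}\label{lem:conflict}
When the trimming loop stops, every active edge $e=uv$ satisfies $\E\varphi_u\varphi_v\lesssim\tau_e\,k^{-9.599}$.
\end{lemma}
\begin{proof}
Let $h=\varphi_u\varphi_v$ and $S=\bary(h)$. Since $f_u,f_v\le1$, we have $h\le(f_uf_v)^{3/4}$. The arc $uv$ passes its test, so for the vector $z$ in \eqref{eq:z},
\[\log\E\big[f_ue^{\ip{g-S}{\nu s_{uv}+z}}\big]\le\log(p_0\log^2n)+b_{uv}-\nu\ip S{s_{uv}}-\frac{|\Pi_uS-c_{uv}|^2}{2\kappa}.\]
The same holds for $vu$. Here $\log(p_0\log^2n)=-\delta^2/2+O(\rho)$.

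Write $S=2t(x_u+x_v)+S'$. By the definition of $\varphi$, both $\ip{S'}{x_u}$ and $\ip{S'}{x_v}$ lie in $[0,1]$. Thus $S'$ has a component of length $O(1)$ in the plane of $x_u$ and $x_v$. By \eqref{eq:geom}, $\Pi_uS=\sqrt3\,t\,s_{uv}+\Pi_uS'$. In the external direct sum $B_u\oplus B_v$, consider
\[\mathbf a=(a_{uv},a_{vu}),\qquad\mathbf w=(\Pi_uS',\Pi_vS'),\qquad\mathbf s=(s_{uv},s_{vu}).\]
Apply Lemma~\ref{lem:two}, and substitute $\frac14\log(M_{uv}M_{vu})=\log\tau_e+C_e$. We get
\begin{align*}
\log\frac{\E h}{\tau_e}&\le-2t^2+\tfrac94t^2-\tfrac34\delta^2+\tfrac1{20}\lambda^2-\tfrac34\eps^2+\tfrac12(\xi^2+\mu^2)-\tfrac{3\sqrt3}2\nu t+\tfrac12Q+O(\rho)\\
&=-\tfrac12(\Psi+\rho^2)+\tfrac12Q+O(\rho),
\end{align*}
where, with $\chi=\sqrt3\,t-r\lambda/5-(1-r)\mu$,
\[Q=\tfrac9{16}|a_{uv}-a_{vu}|^2-\tfrac34|\mathbf a|^2-|S'|^2+\tfrac34|\mathbf w|^2-\tfrac3{4\kappa}|\mathbf w-r\mathbf a+\chi\mathbf s|^2 .\]
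By Lemma~\ref{lem:param} and $e^{\rho^2/2}=k$, it remains to prove that $Q\le O(1)$.

Define $\Gamma(p,p')=(\Pi_up',\Pi_vp)$ on $B_u\oplus B_v$. This operator is symmetric and has norm at most $1/2$. Also $\Gamma\mathbf s=\mathbf s/2$ by \eqref{eq:geom}. The map $L:S'\mapsto\mathbf w$ satisfies $LL^*=I+\Gamma$. Hence
\[|a_{uv}-a_{vu}|^2=\ip{\mathbf a}{(I-\Gamma)\mathbf a},\qquad|S'|^2\ge\ip{\mathbf w}{(I+\Gamma)^{-1}\mathbf w}.\]
Take an orthonormal eigenbasis of $\Gamma$ that contains $\mathbf s/\sqrt2$. Consider any other basis vector. Let $c\in[-\frac12,\frac12]$ be its eigenvalue, and let $a,w$ be the corresponding coordinates of $\mathbf a,\mathbf w$. Its contribution to our bound on $Q$ is
\[\alpha a^2+\beta w^2-\tfrac3{4\kappa}(w-ra)^2,\qquad\text{where }\ \alpha=-\tfrac3{16}(1+3c),\quad\beta=\tfrac34-\tfrac1{1+c}.\]
This is at most $0$ in each of three cases.
\begin{itemize}
\item If $|c|\le1/3$, then $\alpha,\beta\le0$.
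\item If $c<-1/3$, then $\alpha\le3/32$ and $\beta\le-3/4$. Cauchy--Schwarz and \eqref{eq:r} give
\[w^2+(w-ra)^2/\kappa\ge r^2a^2/(1+\kappa)\ge a^2/8 .\]
\item If $c>1/3$, then $\alpha\le-3/8$ and $\beta\le1/12$. Here $\beta w^2\le\frac16(w-ra)^2+\frac16a^2$, while $\frac3{4\kappa}\ge\frac14$.
\end{itemize}
In the direction of $\mathbf s$ we have $\alpha<0$ and $w=\ip{S'}{s_{uv}+s_{vu}}/\sqrt2=O(1)$. Dropping the last square, we see that this direction contributes at most $O(1)$.
\end{proof}

\paragraph{Choosing the parameters.}
The only numerical step is an inequality in one variable.
\begin{proof}[Proof of Lemma~\ref{lem:param}]
By homogeneity we may take $\rho=1$ and $\lambda=7$. For $0\le\sigma\le0.6$, let
\[\theta=\sqrt{3+\sigma^2},\qquad t=\sqrt3/\theta,\qquad\delta=\sigma/\theta,\qquad\mu=\theta/(1-\sigma^2),\qquad\xi=\sigma\mu .\]
Then $t^2+\delta^2=1$ and $1\le\mu\le3$. Define $\eps(\sigma)$ by $7\eps(\sigma)=(7+2\mu)\delta+2\mu\xi$. This function is continuous and vanishes at $0$. So every $\eps\le\eps(0.6)$ equals $\eps(\sigma)$ for some $\sigma$, which we find by bisection.

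Put $z=\sigma^2$. Using $\sqrt3\,t=\theta-\sigma\delta$ and then $\frac32\eps^2-7\sigma\eps\ge-\frac{49}6z$, we get
\begin{align*}
\Psi&=7\theta-7\sigma\eps+\tfrac32\eps^2+\frac{\theta^2}{1-z}+2\delta^2-6.4\\
&\ge\psi(z):=7\sqrt{3+z}-\frac{49}6z+\frac4{1-z}-\frac6{3+z}-5.4 .
\end{align*}
On $[0,1)$ we have $\psi''\ge8-\frac7{4\cdot3^{3/2}}-\frac{12}{27}>7$. Moreover, $\psi(0.16)>8.5999$ and $|\psi'(0.16)|<0.073$. Hence $\psi\ge8.5999-0.073^2/14>8.599$.

For $\eps>\eps(0.6)$, keep the values of $t,\delta,\mu$ from $\sigma=0.6$ and put $\xi=(7\eps-(7+2\mu)\delta)/(2\mu)$. Now $\mu^2>8.2>49/6$, so
\[\frac{d\Psi}{d\eps}=3\eps-\frac{7\xi}\mu\ge3\eps-\frac{49\eps}{2\mu^2}\ge0 .\]
The bound therefore persists for all larger $\eps$.
\end{proof}

The constant in this lemma is close to the limit of the inequality. If $\eps=0$, maximizing over all $\lambda$ and $\mu$ gives $\Psi\le9t^2+\delta^2/2\le9\rho^2$. No choice of these parameters can thus yield an exponent below $1/9$.

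\paragraph{Making progress.}
We can now prove the main result.
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:stop}, Algorithm~\ref{alg:main} runs in polynomial time, and its output is always an independent set. Since $x_u\perp B_u$, the variables $f_u(g)$ and $\ip g{x_u}$ are independent. The expected number of selected vertices is therefore
\[|U|\,p_0\,\big(\Phi(t+1)-\Phi(t)\big)\ge n^{1-o(1)}e^{-(\delta^2+t^2)/2}=n^{1-o(1)}/k .\]
Inactive edges contribute at most $1$ to the expected number of edges between selected vertices. By Lemmas~\ref{lem:conflict} and~\ref{lem:data}(ii), active edges contribute at most
\[n^{2+o(1)}k^{-9.599}=n^{1-\Omega(1)}/k ,\]
because $8.599\cdot0.116295>1$.

The output thus has expected size at least $n^{1-o(1)}/k$, which exceeds $2n^{1-0.1163}$ for large $n$. Repeating the last two lines of the algorithm polynomially many times gives, with high probability, an independent set of size $n^{1-0.1163}$. Removing such sets repeatedly colors $G$ with $O(n^{0.1163})$ colors.
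\end{proof}

\end{document}
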